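# Ricci-pinched three-manifolds and an isoperimetric problem for spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short variational proof that a complete three-manifold with pointwise pinched nonnegative Ricci curvature is flat or compact. We maximize an isoperimetric ratio among maps from the two-sphere, and apply the second variation formula and Gauss–Bonnet to the maximizer. The proof uses no geometric flow, and needs no curvature bound or volume growth assumption.

## 1. Introduction

Let $c\in(0,1]$. A Riemannian three-manifold is *$c$-Ricci pinched* if, at every point, its Ricci eigenvalues $r_1\le r_2\le r_3$ satisfy $r_1\ge c\,r_3\ge0$.

**Theorem.** *A complete, connected, $c$-Ricci pinched three-manifold is flat or compact.*

**Previous results.** This statement is known as Hamilton's pinching conjecture. Chen and Zhu [CZ] proved it for bounded nonnegative sectional curvature. The main theorem of Lott [Lo, Theorem 1.4] proves it when the sectional curvature is bounded and is at least $-A/d(\cdot,m_0)^2$. Deruelle, Schulze and Simon [DSS] removed this lower bound, and Lee and Topping [LT] removed the boundedness assumption.

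Under Euclidean or superquadratic volume growth there are short proofs. Huisken and Koerber [HK] use weak inverse mean curvature flow, and [BMOP, BLOP, CXZ] use potential theory. To my knowledge, every earlier proof of Lott's theorem, or of the full conjecture, has three parts:

1. the construction of a Ricci flow for all time with $|\mathrm{Rm}|\le C/t$;
2. an analysis of collapse, either through Cheeger–Fukaya–Gromov theory and three-manifold topology [Lo], or through the lifted Ricci flows of Deruelle, Lee, Schulze, Simon and Topping [DLSST];
3. a rigidity theorem in the noncollapsed case.

**What is new.** The statement is known; the proof is new. It replaces all three parts by one variational problem on a closed manifold, and gives the full Theorem, hence Lott's. It uses no limit spaces, no topological classification, and no earlier result about pinched manifolds. The collapsed case needs no separate treatment.

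**The idea.** Near a point of positive scalar curvature, small spheres violate the Euclidean isoperimetric inequality $36\pi V^2\le A^3$. Suppose that some sphere maximized $V/A^{3/2}$. The first variation would give $\int H^2<16\pi$, and the second would give $\int\mathrm{Ric}(\nu,\nu)\le0$. By pinching, the ambient curvature would vanish along the sphere. Gauss–Bonnet would then give $\int H^2\ge16\pi$, a contradiction.

In a collapsed manifold, isoperimetric boundaries can be tori, for which this argument fails. We therefore use *maps* from $S^2$, and count enclosed volume with multiplicity. To obtain a maximizer, we modify the function $A^{3/2}$ and close up the manifold far away.

**Credit.** The use of Gauss–Bonnet and pinching on a surface with $\int H^2<16\pi$ comes from [HK]. Isoperimetric comparison by second variation or Gauss–Bonnet goes back to Bavard–Pansu [BP] and Kleiner [K]. The existence proof is a concentration-compactness argument in the tradition of Wente [W], Brezis–Coron [BC] and Lions [Li]; see [Ca, ChZ] for related variational problems for spheres. The conformal weight in Lemma 1 is in the spirit of Hochard [Ho].

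## 2. Standard facts

Besides textbook Riemannian geometry, Nash embedding and uniformization of $S^2$, we use four general facts. Let $g_0$ be the unit round metric on $S^2\subset\mathbb R^3$.

**(F1) Cutoff functions** ([CC, Theorem 6.33], [G, Theorem 2.2]). Let $M$ be complete with $\mathrm{Ric}\ge0$, let $B\subset M$ be compact, and let $\varepsilon>0$. There is $\chi\in C_c^\infty(M,[0,1])$ with $\chi=1$ on $B$ and $|\nabla\chi|,|\Delta\chi|\le\varepsilon$.

**(F2) Wente's inequality** ([W], [BC]). On $W^{1,2}\cap L^\infty(S^2)$, the trilinear form $T(v^1,v^2,v^3)=\int_{S^2}v^1\,dv^2\wedge dv^3$ is alternating, and
$$|T(v^1,v^2,v^3)|\le C\,\|dv^1\|_2\|dv^2\|_2\|dv^3\|_2 .$$

**(F3) Hersch's lemma** ([He]). A finite, nonzero, absolutely continuous measure on $S^2$ can be moved by an orientation-preserving Möbius transformation so that its center of mass is $0\in\mathbb R^3$.

**(F4) Regularity.** Let $N\subset\mathbb R^m$ be a smooth closed submanifold with a smooth two-form $\omega$, and let $\lambda\in\mathbb R$. Let $u\in W^{1,2}(S^2,N)$ be a nonconstant critical point of $\frac12\int|du|^2-\lambda\int u^*\omega$. Then $u$ is smooth, and $du$ has finitely many zeros.

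In (F4), criticality refers to the variations $\Pi(u+tX)$, where $X\in C^\infty(S^2,\mathbb R^m)$ and $\Pi$ is the nearest-point projection to $N$. Continuity of $u$ is [R, Theorem I.2], and smoothness of continuous solutions is classical [LU]. The zeros of $du$ are isolated by Hartman–Wintner [HW], since $|\Delta u|\le C|du|$.

## 3. Setting up the problem

Suppose that $(M,g)$ is complete, connected, $c$-Ricci pinched, noncompact and not flat. We will derive a contradiction. Passing to a double cover if necessary, we assume that $M$ is oriented.

For an orthonormal basis $e_1,e_2,\nu$ we have
$$2\sec(\nu^\perp)=\mathrm{Ric}(e_1,e_1)+\mathrm{Ric}(e_2,e_2)-\mathrm{Ric}(\nu,\nu)\le 2r_3.$$
Hence
$$c\,\sec(\nu^\perp)\le\mathrm{Ric}(\nu,\nu)\qquad\text{for every unit vector }\nu. \tag{1}$$

### The comparison function

Ricci-flat three-manifolds are flat, so the scalar curvature $R$ is positive at some point $p$. The geodesic ball of small radius $s$ about $p$ has volume and boundary area
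$$V_0=\tfrac{4\pi}{3}s^3\Big(1-\tfrac{R(p)}{30}s^2+O(s^3)\Big),\qquad A_0=4\pi s^2\Big(1-\tfrac{R(p)}{18}s^2+O(s^3)\Big).$$
Thus $36\pi V_0^2/A_0^3=1+R(p)s^2/10+O(s^3)$. Fix a small closed ball $B$ for which this ratio exceeds $1$. We can then choose $\beta\in(0,4\sqrt\pi)$, and after it $\theta\in(0,1)$, such that
$$V_0>\frac{2}{3\beta}A_0^{3/2},\qquad \beta^2\Big(\frac14+\frac\theta c\Big)<4\pi. \tag{2}$$

For $L>A_0$, define $F:[0,L)\to[0,\infty)$ by
$$F(0)=0,\qquad F'(a)=\frac1L+\frac{\sqrt a}{\beta(1-\xi)},\qquad\text{where }\xi=(a/L)^\theta .$$
As $L\to\infty$, we have $F(A_0)\to\frac{2}{3\beta}A_0^{3/2}$. Fix $L$ so large that
$$V_0>F(A_0). \tag{3}$$

The function $F$ is increasing and strictly convex. It satisfies $F(a)\ge a/L$, and $F(a)\to\infty$ as $a\to L$ because $1-\xi\le1-a/L$. Dropping the term $1/L$ from the denominators gives, for $0<a<L$,
$$\frac{\sqrt a}{F'(a)}\le\beta(1-\xi),\qquad 0<\frac{aF''(a)}{F'(a)}\le\frac12+\frac{\theta}{1-\xi}. \tag{4}$$

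The data $B,\beta,\theta,L,F$ are now fixed. The only remaining parameter is $\delta\in(0,1)$, which will be taken small at the end.

### Closing up the manifold

**Lemma 1.** *There is a closed oriented three-manifold $(N,g)$ containing an isometric copy of a neighborhood of $B$, with smooth functions $f\ge0$ and $k$ and a smooth two-form $\omega$, such that:*

* **(a)** $d\omega=k\,e^f\,d\mathrm{vol}_g$ *on $N$, and $f=0$, $k=1$ on $B$;*
* **(b)** $|k|\le1$, $\ |\nabla k|\le\delta$, *and* $|\nabla f|^2+|\Delta f|\le\delta e^f$;
* **(c)** $c\,\sec(\nu^\perp)\le\mathrm{Ric}(\nu,\nu)+\delta e^f$ *for every unit vector $\nu$.*

*Proof.* Take $\chi$ from (F1) with $\varepsilon=\delta/8$. Choose a precompact open set $U\supset\operatorname{supp}\chi$, and a compact connected smooth domain $D\subset M$ whose interior contains $\overline U$. Since $M$ is noncompact, $\partial D\ne\emptyset$.

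Let $N$ be the double of $D$, with any smooth metric that agrees with $g$ on the first copy of $U$. Extend $\chi$ by zero. Choose $h\in C^\infty(N)$ with $h=1$ on $U$ and $\int_Nh\,d\mathrm{vol}_g=0$. By de Rham's theorem, $h\,d\mathrm{vol}_g=d\omega$ for some $\omega$.

For $\tau\in(0,1)$ put
$$\eta=\tau+(1-\tau)\chi,\qquad e^f=\eta^{-2},\qquad k=h\eta^2 .$$
Then $f\ge0$, (a) holds, and
$$|\nabla f|^2+|\Delta f|\le\big(6|\nabla\eta|^2+2\eta|\Delta\eta|\big)\eta^{-2}\le\delta e^f .$$
On $U$ we have $k=\eta^2$, so the rest of (b) holds there, and (c) follows from (1). Outside $\operatorname{supp}\chi$ we have $k=\tau^2h$ and $e^f=\tau^{-2}$. Since $N$ is compact and $g,h$ do not depend on $\tau$, (b) and (c) hold there too once $\tau$ is small. ∎

## 4. An extremal sphere

In this section $N$ carries the metric $\hat g=e^fg$, and is isometrically embedded in some $\mathbb R^m$. Constants $C$ may depend on $N$, the embedding and $\omega$; they will not enter the final inequality.

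For $u\in W^{1,2}(S^2,N)$ put
$$E(u)=\frac12\int_{S^2}|du|^2\,dA_{g_0},\qquad V(u)=\int_{S^2}u^*\omega,$$
and let $A(u)$ be the $\hat g$-area of $u$, counted with multiplicity. Define
$$\Lambda=\sup\Big\{\frac{V(u)}{F(E(u))}\ :\ u\in W^{1,2}(S^2,N),\ 0<E(u)<L\Big\}.$$
A reflection of $S^2$ changes the sign of $V$, so $\Lambda\ge0$.

Extend $\omega$ to a smooth compactly supported form $\sum_{i<j}\omega_{ij}\,dy^i\wedge dy^j$ on $\mathbb R^m$. By (F2),
$$V(u)=\sum_{i<j}T\big(\omega_{ij}(u),u^i,u^j\big),\qquad |V(u)|\le C\,E(u)^{3/2}. \tag{5}$$
The function $a^{3/2}/F(a)$ tends to $0$ at both ends of $(0,L)$. In particular, $\Lambda<\infty$.

**Lemma 2.** *Every smooth map $v:S^2\to N$ with $A(v)<L$ satisfies $V(v)\le\Lambda F(A(v))$. Moreover, $\Lambda>1$.*

*Proof.* For $s>0$, consider the metric $g_s=v^*\hat g+sg_0$ on $S^2$. By uniformization, there is an orientation-preserving diffeomorphism $\Phi$ with $\Phi^*g_s$ conformal to $g_0$. Then $V(v\circ\Phi)=V(v)$, and
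$$E(v\circ\Phi)=\frac12\int\operatorname{tr}_{g_s}(v^*\hat g)\,dA_{g_s}\le\operatorname{Area}(g_s).$$
So $V(v)\le\Lambda F(\operatorname{Area}(g_s))$ for small $s$. Letting $s\to0$ proves the inequality.

Now let $v$ be an oriented parametrization of $\partial B$. By Lemma 1(a) and Stokes' theorem, $A(v)=A_0$ and $V(v)=V_0$. Hence $\Lambda>1$ by (3). ∎

**Lemma 3.** *The supremum $\Lambda$ is attained.*

*Proof.* Let $u_n$ be a maximizing sequence; we pass to subsequences freely. By (5) and $\Lambda>0$, we may assume that
$$E(u_n)\to e\in(0,L),\qquad V(u_n)\to\Lambda F(e).$$
Both $E$ and $V$ are invariant under orientation-preserving Möbius transformations. By (F3), we may therefore assume that each measure $\mu_n=\frac12|du_n|^2dA_{g_0}$ has center of mass $0$. Finally, we may assume that $u_n\to u$ weakly in $W^{1,2}$ and almost everywhere, and that $\mu_n\to\mu$ weakly. Then $u\in W^{1,2}(S^2,N)$, and $\mu$ has mass $e$ and center of mass $0$.

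*Step 1: $\mu$ has no atoms.* Suppose that some point has mass $b>0$. Since the center of mass is $0$, we have $b<e$. Use stereographic coordinates centered at this point, with polar coordinates $(\rho,\vartheta)$ and coordinate discs $D_\rho$. If $s_n\to0$ slowly enough, then $\mu_n(D_{s_n})\to b$ and $\mu_n(D_{2s_n})\to b$. Thus
$$\int_{s_n}^{2s_n}\int_0^{2\pi}|\partial_\vartheta u_n|^2\,d\vartheta\,\frac{d\rho}{\rho}\longrightarrow0 .$$
So there are radii $\rho_n\in(s_n,2s_n)$ for which the trace $\gamma_n$ of $u_n$ on $\partial D_{\rho_n}$ is a $W^{1,2}$ loop in $N$ with $\int|\gamma_n'|^2d\vartheta\to0$.

The harmonic extension of $\gamma_n$ to the disc has Dirichlet integral at most $\int|\gamma_n'|^2d\vartheta$, by Fourier series. Its image lies in the convex hull of $\gamma_n$, whose diameter tends to $0$. Projecting it to $N$ gives a disc in $N$ with boundary values $\gamma_n$ and energy $o(1)$.

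Use this disc to replace $u_n$ inside $D_{\rho_n}$, or, after an inversion, outside $D_{\rho_n}$. We obtain two maps in $W^{1,2}(S^2,N)$ whose energies tend to $e-b$ and $b$. The inserted discs contribute $o(1)$ to $V$, because $|v^*\omega|\le C|dv|^2$ for any map $v$. Hence the two values of $V$ add up to $V(u_n)+o(1)$. The definition of $\Lambda$ now gives
$$\Lambda F(e)\le\Lambda F(e-b)+\Lambda F(b).$$
This is impossible, since $F$ is strictly convex and $F(0)=0$.

*Step 2: $V(u_n)\to V(u)$.* Fix $i<j$. Put $(v_n^1,v_n^2,v_n^3)=(\omega_{ij}(u_n),u_n^i,u_n^j)$, and define $v^l$ in the same way from $u$. The differences $w_n^l=v_n^l-v^l$ are uniformly bounded, and tend to $0$ almost everywhere and weakly in $W^{1,2}$.

Expand $T(v^1+w_n^1,v^2+w_n^2,v^3+w_n^3)$. Terms with exactly one $w_n$ tend to $0$ by weak convergence and (F2). Terms with exactly two tend to $0$ by dominated convergence; for example,
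$$|T(v^1,w_n^2,w_n^3)|=|T(w_n^2,v^1,w_n^3)|\le\|w_n^2\,dv^1\|_2\,\|dw_n^3\|_2\to0 .$$
By (5), it remains to show that $T(w_n^1,w_n^2,w_n^3)\to0$.

For small $r>0$, cover $S^2$ by the interiors of finitely many closed discs $Q_\alpha$ of radius $r$, with overlap bounded independently of $r$. Choose smooth $\zeta_\alpha\ge0$, supported in $Q_\alpha$, with $\sum\zeta_\alpha^3=1$. Terms containing $d\zeta_\alpha$ vanish in the limit, because $w_n^l\to0$ in $L^2$. So
$$T(w_n^1,w_n^2,w_n^3)=\sum_\alpha T(\zeta_\alpha w_n^1,\zeta_\alpha w_n^2,\zeta_\alpha w_n^3)+o(1).$$
From $|dv_n^l|\le C|du_n|$ and weak lower semicontinuity, we also get $\limsup_n\|d(\zeta_\alpha w_n^l)\|_2^2\le C\mu(Q_\alpha)$. Hence (F2) gives
$$\limsup_n|T(w_n^1,w_n^2,w_n^3)|\le C\sum_\alpha\mu(Q_\alpha)^{3/2}\le C\max_\alpha\mu(Q_\alpha)^{1/2},$$
with constants independent of $r$. By Step 1, the right side tends to $0$ as $r\to0$.

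*Conclusion.* We have $V(u)=\Lambda F(e)>0$, so $u$ is not constant. Also $E(u)\le e$. Since $F$ is increasing, $u$ attains the supremum. ∎

Fix a maximizer $u$, and put
$$a=E(u)\in(0,L),\qquad\lambda=\frac1{\Lambda F'(a)} .$$
The functional $V-\Lambda F(E)$ has a maximum at $u$, so $u$ is a critical point of $E-\lambda V$. By (F4), $u$ is smooth and $Z=\{du=0\}$ is finite.

In oriented conformal coordinates $(x,y)$, the Euler–Lagrange equation is
$$\langle u_{xx}+u_{yy},X\rangle=-\lambda\,d\omega(X,u_x,u_y)\qquad\text{for all }X\in T_uN .$$
Thus $u_{xx}+u_{yy}$ is orthogonal to $u_x$ and $u_y$, and the Hopf differential $(u_z\cdot u_z)\,dz^2$ is holomorphic. On $S^2$ it must vanish. Therefore $u$ is a conformal immersion on $\Sigma=S^2\setminus Z$, and $A(u)=E(u)=a$.

## 5. Proof of the Theorem

From now on, all geometric quantities refer to the metric $g$ on $N$. Unmarked integrals are taken over $\Sigma$ with the area element of $u^*g$. Thus
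$$\int1\le\int e^f=a<L.$$
Let $\nu$ be the unit normal for which $(\nu,u_x,u_y)$ is positively oriented. Let $\mathrm{II}$ be the second fundamental form, and let $H=\operatorname{div}_\Sigma\nu$ be its trace. We write $f_\nu$ and $k_\nu$ for normal derivatives.

Put $W=\int\lambda^2k^2$. Since $|k|\le1$ and $\Lambda>1$, (4) gives
$$W\le\lambda^2a\le\beta^2(1-\xi)^2\le\beta^2,\qquad \frac{aF''(a)}{F'(a)}\,W\le\frac W2+\theta\beta^2. \tag{6}$$

### First variation

For $\varphi\in C_c^\infty(\Sigma)$, let $u_t=\exp_u(t\varphi\nu)$, and write $A(t)=A(u_t)$ and $V(t)=V(u_t)$. Then
$$A'(0)=\int(H+f_\nu)\,\varphi\,e^f,\qquad V'(0)=\int k\,\varphi\,e^f .$$
By Lemma 2, the function $\Lambda F(A(t))-V(t)$ is nonnegative near $t=0$, and it vanishes at $t=0$. Its first derivative there is zero for every $\varphi$, so
$$H+f_\nu=\lambda k. \tag{7}$$
In particular, $H$ is bounded. By (6) and Lemma 1(b),
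$$\int H^2\le\big(\beta+\sqrt{\delta L}\,\big)^2. \tag{8}$$

### Second variation

The second derivative of the same function is nonnegative at $t=0$. That is,
$$0\le(A-\lambda V)''(0)+\frac{F''(a)}{F'(a)}A'(0)^2 .$$
At $t=0$ we have the standard formulas
$$\partial_tH=-\Delta_\Sigma\varphi-\big(|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu)\big)\varphi,\qquad\nabla_t\nu=-\nabla^\Sigma\varphi.$$
Using (7) and integrating by parts, we obtain
$$\begin{aligned}(A-\lambda V)''(0)&=\int\partial_t(H+f_\nu-\lambda k)\,\varphi\,e^f\\&=\int\Big(|\nabla^\Sigma\varphi|^2-\big(|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu)-\nabla^2f(\nu,\nu)+\lambda k_\nu\big)\varphi^2\Big)e^f .\end{aligned}$$
Since $|\mathrm{II}|^2\ge H^2/2$, it follows that
$$0\le\int\Big(|\nabla^\Sigma\varphi|^2-\big(\tfrac12H^2+\mathrm{Ric}(\nu,\nu)-\nabla^2f(\nu,\nu)+\lambda k_\nu\big)\varphi^2\Big)e^f+\frac{F''(a)}{F'(a)}\Big(\int\lambda k\varphi\,e^f\Big)^2. \tag{9}$$

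Inequality (9) extends to all $\varphi\in C^\infty(S^2)$. Indeed, $Z$ is finite and the Dirichlet integral is conformally invariant. So there are logarithmic cutoffs $\sigma_j\in C_c^\infty(\Sigma,[0,1])$ with $\sigma_j\to1$ pointwise on $\Sigma$ and $\int|\nabla^\Sigma\sigma_j|^2\to0$. All coefficients in (9) are bounded, so we may apply it to $\sigma_j\varphi$ and let $j\to\infty$.

Take $\varphi=e^{-f/2}\circ u$. By Cauchy–Schwarz, $\big(\int\lambda k\,e^{f/2}\big)^2\le aW$. By (6), the last term of (9) is then at most $W/2+\theta\beta^2$.

For the other terms we use two identities, the second of which follows from (7):
$$\nabla^2f(\nu,\nu)=\Delta f-\Delta_\Sigma f-Hf_\nu,\qquad \tfrac12H^2+Hf_\nu=\tfrac12\lambda^2k^2-\tfrac12f_\nu^2 .$$
Moreover, conformal invariance gives $\int\Delta_\Sigma f=\int_{S^2}\Delta_{g_0}(f\circ u)\,dA_{g_0}=0$. So (9) yields
$$0\le\int\Big(\tfrac14|\nabla^\Sigma f|^2+\tfrac12f_\nu^2+\Delta f-\lambda k_\nu-\mathrm{Ric}(\nu,\nu)\Big)-\frac W2+\Big(\frac W2+\theta\beta^2\Big).$$
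The terms $W/2$ cancel. By (6) we have $\lambda a\le\beta\sqrt L$, so Lemma 1(b) gives
$$\int\mathrm{Ric}(\nu,\nu)\le\theta\beta^2+\delta\big(L+\beta\sqrt L\,\big). \tag{10}$$

### Gauss–Bonnet

We claim that
$$4\pi\le\int\Big(\sec(\nu^\perp)+\tfrac14H^2\Big). \tag{11}$$
By the Gauss equation, the integrand is at least the Gauss curvature $K$ of $\Sigma$. So (11) is Gauss–Bonnet when $Z$ is empty.

In general, write $u^*g=e^{2\psi}g_0$ on $\Sigma$. Then $K\,dA=(1-\Delta_{g_0}\psi)\,dA_{g_0}$, and $\psi\to-\infty$ at $Z$. For a regular value $-t$ of $\psi$, the set $\Sigma_t=\{\psi\ge-t\}$ is compact, and $\psi$ has negative outward derivative along its boundary. By the divergence theorem,
$$\int_{\Sigma_t}\Big(\sec(\nu^\perp)+\tfrac14H^2\Big)dA\ \ge\ \int_{\Sigma_t}K\,dA\ \ge\ \operatorname{Area}_{g_0}(\Sigma_t).$$
The integrand on the left is bounded, so letting $t\to\infty$ proves (11).

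### Conclusion

Insert Lemma 1(c), (10) and (8) into (11). This gives
$$4\pi\le\frac{\theta\beta^2+\delta\big(2L+\beta\sqrt L\,\big)}{c}+\frac14\big(\beta+\sqrt{\delta L}\,\big)^2 .$$
This numerical inequality holds for every $\delta\in(0,1)$, and $c,\beta,\theta,L$ do not depend on $\delta$. Letting $\delta\to0$ gives $4\pi\le\beta^2(\frac14+\frac\theta c)$, which contradicts (2). The Theorem is proved. ∎
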